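\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ex}[thm]{Example}

\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\mf}[1]{\mathfrak{#1}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\mtx}[1]{\left[\,\begin{matrix} #1\end{matrix}\,\right]}

\begin{document}
\title{Twisted Linear Periods on General Linear Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\F$ be a local field, $G=\GL_{p+q}(\F)$, and $H$ the symmetric subgroup
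$\GL_p(\F)\times\GL_q(\F)$. We prove that $\dim\Hom_H(\pi,\chi)\le 1$ for every
irreducible admissible representation $\pi$ of $G$ and every character $\chi$ of
$H$. There is no condition on $p$, $q$, $\chi$ or the characteristic of $\F$. The
proof rests on two integral invariants of a matrix pencil and their behavior under
degeneration. Together with the regularity theorem of Li, Xiao and Yu, it also
gives multiplicity one for all characters and all complex symmetric pairs.
\end{abstract}
\maketitle

\section{Introduction}

Linear periods are the functionals on a representation of $\GL_{p+q}$ that
transform by a character under $\GL_p\times\GL_q$. They enter the integral
representations of $L$-functions of Friedberg and Jacquet \cite{FJ}, where the
character varies with the complex parameter. Their uniqueness for the trivial
character is due to Jacquet and Rallis \cite{JR} and, over $\R$ and $\C$, to
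Aizenbud and Gourevitch \cite{AG}. For other characters, the results known to us
restrict either the character or the block sizes.

{\small
\begin{table}[h]
\caption{Earlier uniqueness theorems for linear periods}
\centering
\begin{tabular}{|c|c|c|c|}
\hline
{\bf Sizes} & {\bf Characters} & {\bf Field} & {\bf Source}\\ \hline
all $p,q$ & trivial & characteristic $0$ & \cite{JR,AG}\\ \hline
$p=1$ & all & characteristic $0$ & \cite{AGRS,SZ2}\\ \hline
$q=p$ & all but countably many & characteristic $0$ & \cite{CS}\\ \hline
$q=p+1$ & ``good'' characters & characteristic $0$ & \cite{Lu}\\ \hline
\end{tabular}
\end{table}
}

In this paper we remove all of these restrictions. In particular, we settle the
exceptional characters left open by Chen and Sun \cite{CS}. Characters are
continuous and need not be unitary. Over $\R$ and $\C$, admissible representations
are Casselman--Wallach representations and functionals are continuous. The first
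main result is the following.

\begin{thm}\label{main}
Let $\F$ be a local field of any characteristic, $G=\GL_{p+q}(\F)$ and
$H=\GL_p(\F)\times\GL_q(\F)$. Let $\chi$ be a character of $H$.
\begin{enumerate}
\item If a distribution $T$ on $G$ satisfies
\begin{equation}\label{bi}
T(hgh')=\chi(h)\chi(h')\,T(g),\qquad h,h'\in H,
\end{equation}
then $T(g^t)=T(g)$.
\item For every irreducible admissible representation $\pi$ of $G$,
$$\dim\Hom_H(\pi,\chi)\le 1.$$
\end{enumerate}
\end{thm}

Here and below, distributions over $\R$ and $\C$ are tempered. Theorem \ref{main}
is reduced to two statements on vector spaces, which form the second main result.
Let $M_{n,m}$ be the space of $n\times m$ matrices over $\F$, and $M_k:=M_{k,k}$.

\begin{thm}\label{linear}
Let $\F$ be a local field and $\mu$ a character of $\F^\times$.
\begin{enumerate}
\item If a distribution $T$ on $M_k\oplus M_k$ satisfies
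\begin{equation}\label{mu}
T(cud^{-1},cvd^{-1})=\mu(\det c/\det d)\,T(u,v),\qquad c,d\in\GL_k(\F),
\end{equation}
then $T(u^t,v^t)=T(u,v)$.
\item If a distribution $T$ on $M_{n,m}\oplus M_{m,n}$ satisfies
\begin{equation}\label{inv}
T(bxa^{-1},ayb^{-1})=T(x,y),\qquad a\in\GL_m(\F),\ b\in\GL_n(\F),
\end{equation}
then $T(y^t,x^t)=T(x,y)$.
\end{enumerate}
\end{thm}

Over $\C$, van Dijk's conjecture that symmetric pairs are Gelfand pairs was
recently proved by Li, Xiao and Yu \cite{LXY}; see also Ge \cite{Ge}. It concerns
the trivial character. The third main result extends it to all characters.

\begin{thm}\label{complex}
Let $G$ be a connected complex reductive group, $\theta$ an algebraic involution
of $G$, and $H$ an open subgroup of $G^\theta$. Then $\dim\Hom_H(\pi,\chi)\le1$ for
every irreducible admissible representation $\pi$ of $G$ and every character
$\chi$ of $H$.
\end{thm}

The proof of Theorem \ref{complex} uses the preprint \cite{LXY}. Theorems
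\ref{main} and \ref{linear} do not depend on it.

Our method resembles the analysis by Huang and He \cite{HH} of the orbits of
$G(U)\times G(W)$ on an isotropic Grassmannian. They split a subspace into
degenerate pieces and a piece that is a graph, record the pieces by a few integers,
read the stabilizer from the splitting, and show that the integers govern the
degenerations of orbits. We take similar steps for double cosets and for matrix
pencils, although no theorem of \cite{HH} is needed. The integers select an
extremal point in the support of a distribution, and a one-parameter subgroup of
its stabilizer gives an \emph{inequality} for the character $\mu$ (Theorem
\ref{singular}). The Fourier transform reverses this inequality, so no
exceptional character remains.

Several ideas are borrowed. Comparing the support of a distribution with that
of its Fourier transform is central to \cite{JR,AG,CS}, where it is applied to the
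nilpotent cone. Lemma \ref{rallis} is the general linear case of a theorem of
Rallis \cite{Ra,KS}; we include a proof to cover all characteristics. Section 5 is
a Gaussian argument of the kind used over $\C$ in \cite{LXY}.

Section 2 gives a normal form for double cosets. Theorem \ref{linear} is proved in
Sections 3--5, Theorem \ref{main} in Section 6, and Theorem \ref{complex} in
Section 7.

\section{Preliminary}

\subsection{Settings}
Let $|\cdot|$ be the normalized absolute value of $\F$, and $\psi$ a nontrivial
unitary additive character. Fourier transforms are taken with self-dual measures.

By a \emph{distribution} we mean a generalized function. It is a functional on the
locally constant compactly supported densities if $\F$ is non-archimedean, and a
continuous functional on the Schwartz densities otherwise. Distributions pull back
along submersions, and we write them as functions. On groups and vector spaces,
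Haar measure identifies densities with functions.

Given an involution $\tau$, we call $T$ \emph{odd} if $T\circ\tau=-T$. In Theorems
\ref{main} and \ref{linear}, transposition preserves the equivariance condition.
So it suffices to show that the odd equivariant distributions vanish.

We use the standard restriction to a slice. Let a group $\Gamma$ act on $X$, and
let $T(\gamma x)=\eta(\gamma)T(x)$ for a character $\eta$. A submanifold
$Y\subseteq X$ is a \emph{slice} if $\Gamma\times Y\to X$ is a submersion. The
pull-back of $T$ is then $\eta\boxtimes T|_Y$ for a unique $T|_Y$, and
\begin{equation}\label{slice}
\supp T|_Y=Y\cap\supp T.
\end{equation}
Restriction commutes with the elements of $\Gamma$ that preserve $Y$. It also
commutes with an involution that preserves $Y$, normalizes $\Gamma$ and fixes
$\eta$. It preserves temperedness when the data are semialgebraic.

\subsection{The Gelfand--Kazhdan criterion}
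We recall two results. They are in \cite{GK,BZ} for non-archimedean fields of any
characteristic. Over $\R$ and $\C$, see \cite[\S7.6 and \S8.2]{AG} for the first
and \cite{SZ1} for the second.

\begin{thm}\label{conj}
Every conjugation invariant distribution on $\GL_k(\F)$ is invariant under
transposition. The contragredient $\pi^\vee$ of an irreducible admissible
representation $\pi$ of $\GL_k(\F)$ is isomorphic to $g\mapsto\pi((g^t)^{-1})$.
\end{thm}

The first assertion also holds on $M_k$, which is covered by the translates of
$\GL_k(\F)$ by scalar matrices.

\begin{thm}\label{GK}
Let $G$ be the group of $\F$-points of a reductive group, $H$ a closed subgroup,
and $\chi$ a character of $H$. Let $\iota$ be an involutive anti-automorphism of
$G$ preserving $H$ and $\chi$. If every distribution on $G$ satisfying \eqref{bi}
is $\iota$-invariant, then for every irreducible admissible $\pi$,
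$$\dim\Hom_H(\pi,\chi)\cdot\dim\Hom_H(\pi^\vee,\chi^{-1})\le1.$$
\end{thm}

\subsection{A normal form for the double cosets}
Let $(G,H)$ be as in Theorem \ref{main}. Write $V=\F^{p+q}=U\oplus W$, so that
$H=\GL(U)\times\GL(W)$. Let $e$ be the projection onto $U$ along $W$, and put
$$\zeta(g):=(e-g^{-1}eg)^2,\qquad g\in G.$$
For nonnegative integers $m,n,k$ with $m+k=p$ and $n+k=q$, define
\begin{equation}\label{s}
s(x,y,u,v):=\mtx{1_m&0&y&0\\0&u&0&1_k\\x&0&1_n&0\\0&1_k&0&v},
\end{equation}
where $x\in M_{n,m}$, $y\in M_{m,n}$ and $u,v\in M_k$. Such a matrix preserves
the sum $V_1$ of the first and third coordinate blocks, and the sum $V_2$ of the
second and fourth. Let $Y_k$ be the set of invertible matrices $s$ of this form for
which $\zeta(s)|_{V_1}$ and $\zeta(s)|_{V_2}$ have coprime characteristic
polynomials.

\begin{lem}\label{normal}
Every double coset $HgH$ meets some $Y_k$. Each $Y_k$ is a slice for the action of
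$H\times H$ on $G$.
\end{lem}

\begin{proof}
Put $e':=g^{-1}eg$. The operator $\zeta=\zeta(g)$ commutes with $e$ and $e'$, and
$1-\zeta=(e+e'-1)^2$. Decompose $V=V_1'\oplus V_2'$ so that $1-\zeta$ is invertible
on $V_1'$ and nilpotent on $V_2'$. Both summands are stable under $e$ and $e'$.
Hence each of $V_j'$ and $gV_j'$ is the sum of its intersections with $U$ and $W$.

On $V_1'$ the operator $e+e'-1$ is invertible. It equals $e'$ on $eV_1'$ and
$-(1-e')$ on $(1-e)V_1'$. Since $eg=ge'$, the two diagonal blocks of
$g:V_1'\to gV_1'$ are invertible. Let $m$ and $n$ be their sizes.

On $V_2'$ the operator $e-e'$ is invertible. It equals $1-e'$ on $eV_2'$ and $-e'$
on $(1-e)V_2'$. So the two off-diagonal blocks of $g:V_2'\to gV_2'$ are invertible,
and $p-m=q-n=:k$. Choose bases in the source and the target that turn these four
invertible blocks into identity matrices. This gives an element of $HgH\cap Y_k$.

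Now let $s\in Y_k$ and $e':=s^{-1}es$. We must show that $\mf hs+s\mf h+T_sY_k$ is
all of $\Hom(V,V)$, where $\mf h$ is the Lie algebra of $H$. This sum is compatible
with the decomposition into the spaces $\Hom(V_i,V_j)$. For $i=j$, the term
$\mf hs$ varies the identity blocks of \eqref{s} arbitrarily, and $T_sY_k$ varies
the other blocks.

For $i\ne j$, multiply by $s^{-1}$. We need the maps commuting with $e$ and the maps
commuting with $e'$ to span $\Hom(V_i,V_j)$. If $Z\in\Hom(V_j,V_i)$ is orthogonal
to both under the trace pairing, then
$$Ze=(1-e)Z,\qquad Ze'=(1-e')Z.$$
So $Z$ anticommutes with $e-e'$ and commutes with $\zeta(s)$. The coprimality
condition gives $Z=0$.
\end{proof}

\section{Matrix Pencils}

\subsection{The invariants of a pencil}
A \emph{pencil} is a pair $z=(u,v)$ of linear maps $A\to B$ between finite
dimensional vector spaces over $\F$. For another pencil $z':A'\to B'$, define
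\begin{gather*}
\delta_{z,z'}:\Hom(A,A')\oplus\Hom(B,B')\to\Hom(A,B')^{2},\\
\delta_{z,z'}(\alpha,\beta):=\beta z-z'\alpha .
\end{gather*}
Its kernel is the space of morphisms $z\to z'$, and its cokernel is
$\operatorname{Ext}^1(z,z')$.

Let $\mc C(z)$ be the cokernel of the map of sheaves
$$\lambda_0u+\lambda_1v:\ A\otimes\mc O(-1)\longrightarrow B\otimes\mc O$$
on the projective line over $\F$. Denote
\begin{equation}\label{ri}
r(z):=\operatorname{rank}\mc C(z),\qquad i(z):=\deg\bigl(\mc C(z)/\text{torsion}\bigr).
\end{equation}
We call $z$ \emph{free} if the map of sheaves is injective and $\mc C(z)$ is
locally free. In that case
\begin{equation}\label{free}
\dim A=i(z),\qquad\dim B=i(z)+r(z),\qquad H^0(\mc C(z))=B.
\end{equation}
We call $z$ \emph{full} if $r(z)=0$. Both conditions are open. A square pencil is
\emph{regular} if $r(z)=0$, that is, if $\det(u+\lambda v)\ne0$ for some
$\lambda\in\F$. Otherwise it is \emph{singular}.

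The next lemma is part of Kronecker's theory; see \cite[Ch.~XII]{Ga} and
\cite[\S VIII.7]{ARS}. The free pencils are the preprojective modules, and the full
pencils are the sums of regular and preinjective modules. Part (2) may be checked
over an algebraic closure of $\F$.

\begin{lem}\label{kronecker}
\text{}
\begin{enumerate}
\item Every pencil is the direct sum of a free pencil and a full pencil.
\item If $z_1$ is free and $z_2$ is full, then $\delta_{z_1,z_2}$ is surjective and
$\delta_{z_2,z_1}$ is injective.
\end{enumerate}
\end{lem}

Let $z=z_1\oplus z_2\in M_k\oplus M_k$ be decomposed in this way, with invariants
$(r,i)$. Then $z_1$ maps $\F^i$ to $\F^{i+r}$, and $z_2$ maps $\F^{k-i}$ to
$\F^{k-i-r}$. So the image of $\delta_{z_2,z_1}$ has codimension
\begin{equation}\label{codim}
2(k-i)(i+r)-(k-i)i-(k-i-r)(i+r)=r(k+r).
\end{equation}

\begin{ex}
Let $k=2$. A general pencil whose two matrices have a common kernel has
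$(r,i)=(1,1)$, and its transpose has $(r,i)=(1,0)$. Thus transposition does not
preserve the orbits of singular pencils.
\end{ex}

\subsection{Degenerations of pencils}
A block triangular pencil degenerates to its block diagonal part. The invariants
\eqref{ri} detect whether the orbit changes.

\begin{lem}\label{degen}
Let $z_1$ be free, $z_2$ full, and $z=\mtx{z_1&Z\\0&z_2}$. Then $r(z)\le r(z_1)$.
If $r(z)=r(z_1)$, then $i(z)\ge i(z_1)$. If both equalities hold, then $Z$ is in
the image of $\delta_{z_2,z_1}$.
\end{lem}

\begin{proof}
The sequence $\mc C(z_1)\to\mc C(z)\to\mc C(z_2)\to0$ is exact, and $\mc C(z_2)$
is torsion. So the map of vector bundles
$$\mc C(z_1)\longrightarrow\mc C(z)/\text{torsion}$$
is generically surjective. This gives the first inequality. If the ranks agree,
the map is injective, which gives the second. If the degrees also agree, it is an
isomorphism, and we obtain a retraction $\mc C(z)\to\mc C(z_1)$.

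Write $z:A\to B$ and $z_1:A_1\to B_1$. By \eqref{free}, the composite
$B\otimes\mc O\to\mc C(z)\to\mc C(z_1)$ lifts uniquely to a linear map $B\to B_1$.
This lift carries the image of $A\otimes\mc O(-1)$ into the subsheaf
$A_1\otimes\mc O(-1)$. It therefore defines a morphism $z\to z_1$ that is the
identity on $z_1$. Write its components as $[\,1\ \ \alpha\,]:A\to A_1$ and
$[\,1\ \ \beta\,]:B\to B_1$. Then $Z+\beta z_2=z_1\alpha$.
\end{proof}

\subsection{Distributions supported on singular pencils}
Define the real number $\kappa(\mu)$ by requiring that $\mu(\lambda)$ have modulus
$|\lambda|^{-\kappa(\mu)}$.

\begin{thm}\label{singular}
Let $X\subseteq M_k\oplus M_k$ be an open subset stable under
$\GL_k(\F)\times\GL_k(\F)$. Suppose that a nonzero distribution $T$ on $X$
satisfies \eqref{mu} and is supported on singular pencils. Then
$\kappa(\mu)\ge k+1$.
\end{thm}

\begin{proof}
Choose $z\in\supp T$ with $r:=r(z)\ge1$ minimal and, subject to this, with
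$i:=i(z)$ maximal. By Lemma \ref{kronecker}, we may assume that $z=z_1\oplus z_2$
with $z_1$ free and $z_2$ full. Let $N$ be a linear complement to the image of
$\delta_{z_2,z_1}$. By \eqref{codim}, $\dim N=r(k+r)$.

Choose an open neighborhood $\Omega$ of $(z_1,z_2)$ such that, for every
$(z_1',z_2')\in\Omega$:
\begin{itemize}
\item $z_1'$ is free, $z_2'$ is full, and $z_1'\oplus z_2'\in X$;
\item $N$ is a complement to the image of $\delta_{z_2',z_1'}$.
\end{itemize}
Put
$$Y:=\left\{\mtx{z_1'&Z\\0&z_2'}\ \Big|\ (z_1',z_2')\in\Omega,\ Z\in N\right\}.$$
The stabilizer of $z$ contains the one-parameter group
\begin{equation}\label{torus}
c=\diag(\lambda1_{i+r},1_{k-i-r}),\qquad d=\diag(\lambda1_i,1_{k-i}),
\qquad\lambda\in\F^\times.
\end{equation}
It acts on $Y$ by $Z\mapsto\lambda Z$, and $\det c/\det d=\lambda^r$.

At a point of $Y$ with $Z=0$, the tangent spaces of $Y$ and of the orbit span
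$M_k\oplus M_k$, by Lemma \ref{kronecker}(2) and the choice of $N$. The points of
$Y\cap X$ with this property form an open subset of $Y$ stable under
\eqref{torus}, hence all of $Y$. So $Y$ is a slice in $X$, and $T|_Y$ is nonzero
near $z$ by \eqref{slice}. It satisfies
\begin{equation}\label{homog}
T|_Y(z_1',z_2',\lambda Z)=\mu(\lambda)^r\,T|_Y(z_1',z_2',Z).
\end{equation}

Let $z'\in Y\cap\supp T$. Its block $z_1'$ has invariants $(r,i)$ by \eqref{free}.
Lemma \ref{degen} and the choice of $z$ give $r(z')=r$, then $i(z')=i$, and then
$Z\in N\cap\operatorname{Im}\delta_{z_2',z_1'}=\{0\}$. Hence $T|_Y$ is supported
on $Z=0$.

If $\F$ is non-archimedean, $T|_Y$ is the product of a distribution on $\Omega$
and the delta function $\delta_0(Z)$. Since
$\delta_0(\lambda Z)=|\lambda|^{-\dim N}\delta_0(Z)$, equation \eqref{homog} gives
$r\kappa(\mu)=\dim N$. If $\F$ is archimedean, then near $z$ the distribution
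$T|_Y$ is uniquely a finite sum of products of distributions on $\Omega$ with
derivatives of $\delta_0$. For real $\lambda>0$, a derivative of order $j$
contributes a further factor $\lambda^{-j}$. So $r\kappa(\mu)\ge\dim N$. In both
cases $\kappa(\mu)\ge k+r$.
\end{proof}

\subsection{Invariance under transposition}

\begin{proof}[Proof of Theorem \ref{linear}(1)]
Let $T$ be odd and satisfy \eqref{mu}. The set $\{u=1_k\}$ is a slice stable under
transposition. The restriction of $T$ to it is odd and conjugation invariant, so
it vanishes by Theorem \ref{conj}. Thus $T$ vanishes where $\det u\ne0$. The maps
$(u,v)\mapsto(u+\lambda v,v)$ commute with the group and with transposition, so $T$
vanishes on all regular pencils. If $T\ne0$, Theorem \ref{singular} gives
$\kappa(\mu)\ge k+1$.

Let $\widehat T$ be the Fourier transform of $T$ for the kernel
$\psi(\tr(u^tu'+v^tv'))$. It is odd as well. The element $(c,d)$ acts on
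$M_k\oplus M_k$ with determinant $(\det c/\det d)^{2k}$, so $\widehat T$ satisfies
\eqref{mu} with the character $\mu^{-1}|\cdot|^{-2k}$. If $T\ne0$, the same
argument gives $2k-\kappa(\mu)\ge k+1$. The two inequalities are incompatible.
\end{proof}

\begin{cor}\label{twisted}
If a distribution $T$ on $M_k\oplus M_k$ satisfies
$$T(cud^{-1},dvc^{-1})=\mu(\det c/\det d)\,T(u,v),\qquad c,d\in\GL_k(\F),$$
then $T(u^t,v^t)=T(u,v)$.
\end{cor}

\begin{proof}
The partial Fourier transform in $v$ for the kernel $\psi(\tr vv')$ commutes with
transposition. It takes $T$ to a distribution satisfying \eqref{mu} with the
character $\mu|\cdot|^{-k}$.
\end{proof}

\section{Rectangular Matrices over a Non-archimedean Field}

In this section $\F$ is non-archimedean, with ring of integers $\mf o$ and residue
field $\mf f$ of order $Q$. We prove Theorem \ref{linear}(2). By symmetry we may
assume that $n\ge m\ge1$.

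\subsection{Passage to a Grassmannian}
Let $E:=\F^m\oplus\F^m$, with the symplectic form
$$\langle(w,w'),(y,y')\rangle:=w^ty'-y^tw'.$$
We write $(y;y')$ for the matrix with $y$ placed above $y'$. The partial Fourier
transform
\begin{equation}\label{partial}
f\longmapsto\phi,\qquad\phi(y;y'):=\int_{M_{n,m}}f(x,y)\,\psi(\tr xy')\,dx,
\end{equation}
identifies $C_c^\infty(M_{n,m}\oplus M_{m,n})$ with
$\mc S:=C_c^\infty(M_{2m,n})=C_c^\infty(E^n)$. Let $\GL(E)\times\GL_n(\F)$ act on
$\mc S$ by
\begin{equation}\label{action}
((g,b)\phi)(z):=|\det g|^{-n/2}\,|\det b|^{m}\,\phi(g^{-1}zb).
\end{equation}
The action of $(a,b)$ in \eqref{inv} becomes that of $(\diag(a,a),b)$. By Fourier
inversion, the involution $f(x,y)\mapsto f(y^t,x^t)$ becomes
$$(\tau\phi)(y;y')=\iint\phi(w;w')\,\psi\bigl(\tr(w^ty'-y^tw')\bigr)\,dw\,dw'.$$
This is the symplectic Fourier transform on $E^n$. It commutes with
$\mathrm{Sp}(E)$.

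Let $X\subset M_{2m,m}=M_m\oplus M_m$ be the set of matrices of rank $m$. Let $I$
be the space of locally constant functions $\Phi$ on $X$ such that
$$\Phi(zd)=|\det d|^{-n}\Phi(z),\qquad d\in\GL_m(\F).$$
These are the sections of a line bundle on the Grassmannian $\Gr(m)$ of
$m$-dimensional subspaces of $E$. Let $g\in\GL(E)$ act on $I$ by
$|\det g|^{-n/2}\Phi(g^{-1}z)$. The map
$$\rho:\mc S\to I,\qquad(\rho\phi)(z):=\int_{M_{m,n}}\phi(zw)\,dw,$$
is $\GL(E)$-equivariant and $\GL_n(\F)$-invariant.

\begin{lem}\label{rallis}
The map $\rho$ identifies the $\GL_n(\F)$-coinvariants $R$ of $\mc S$ with $I$.
\end{lem}

\begin{proof}
Let $O_j\subseteq M_{2m,n}$ be the set of matrices of rank $j$. The space
$C_c^\infty(O_j)$ is induced from the stabilizer in $\GL(E)$ of a $j$-dimensional
subspace $S$. The inducing space consists of the test functions on the set of
surjections $\F^n\to S$, which is a single $\GL_n(\F)$-orbit.

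Additive Haar measure on this orbit is invariant under
$\phi\mapsto|\det b|^j\phi(\,\cdot\,b)$. If $j<n$, then $|\det|$ is nontrivial on
the stabilizer of a point, so no other exponent admits an invariant functional.
Hence the coinvariants of $C_c^\infty(O_j)$ for \eqref{action} vanish unless $j=m$
or $j=n$. For $j=m$, the formula for $\rho$ identifies them with $I$.

For $m<j=n\le2m$, the invariant functional on the orbit of $z$ is
$$\phi\longmapsto\int_{\GL_n(\F)}\phi(zb)\,|\det b|^m\,d^\times b.$$
It identifies the coinvariants of $C_c^\infty(O_n)$ with the representation $J$
obtained by normalized parabolic induction from the trivial character of
$\GL_n(\F)\times\GL_{2m-n}(\F)$. The two corresponding segments are nested, so $J$
is irreducible \cite[Theorem 4.2]{Z}. Put $J:=0$ if $n=m$ or $n>2m$.

Taking coinvariants is right exact. The filtration of $\mc S$ by rank therefore
gives an exact sequence
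$$J\longrightarrow R\stackrel{\rho}{\longrightarrow}I\longrightarrow0.$$
It remains to show that the first map is zero when $m<n\le2m$. Let $\phi_0$ be the
characteristic function of the set of $z\in M_{2m,n}(\mf o)$ whose reduction
$\bar z$ is injective. Its class in $J$ is nonzero by positivity, so it generates
$J$.

For a subspace $K\subseteq\mf f^n$, let $\phi_K$ be the characteristic function of
$\{z\in M_{2m,n}(\mf o)\mid\bar zK=0\}$. M\"obius inversion on the lattice of
subspaces gives
$$\phi_0=\sum_K(-1)^{\dim K}\,Q^{\binom{\dim K}{2}}\,\phi_K.$$
Let $\mathbf 1$ be the characteristic function of $M_{2m,n}(\mf o)$. Then
$\phi_K(z)=\mathbf 1(zb)$ for some $b$ with $|\det b|=Q^{\dim K}$. So
$[\phi_K]=Q^{-m\dim K}[\mathbf 1]$ in $R$. By the Gaussian binomial theorem,
$$[\phi_0]=\prod_{l=0}^{n-1}(1-Q^{\,l-m})\cdot[\mathbf 1].$$
The factor with $l=m$ is zero.
\end{proof}

\begin{lem}\label{perp}
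The supports of $\rho\phi$ and $\rho(\tau\phi)$ in $\Gr(m)$ correspond under
$S\mapsto S^\perp$. Moreover,
$$\rho(\tau\phi)(1_m;B)=(\rho\phi)(1_m;B^t),\qquad B\in M_m.$$
\end{lem}

\begin{proof}
The integral of $\tau\phi$ over $S^n$ is a positive multiple of the integral of
$\phi$ over $(S^\perp)^n$. This proves the first assertion. By \eqref{partial},
$$(\rho\phi)(1_m;B)=\iint f(x,y)\,\psi(\tr xBy)\,dx\,dy.$$
The second assertion follows from $\tr(y^tBx^t)=\tr(xB^ty)$.
\end{proof}

\subsection{Invariance under transposition}

\begin{proof}[Proof of Theorem \ref{linear}(2) for non-archimedean $\F$]
By Lemma \ref{rallis}, an odd distribution satisfying \eqref{inv} has the form
$\ell\circ\rho$. Here $\ell$ is a functional on $I$ invariant under the matrices
$\diag(a,a)$, and $\ell\circ\rho\circ\tau=-\ell\circ\rho$. Compose $\ell$ with the
surjection
$$C_c^\infty(X)\to I,\qquad
\varphi\longmapsto\int_{\GL_m(\F)}\varphi(zd)\,|\det d|^n\,d^\times d.$$
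Using additive Haar measure on $X$, we get a distribution $T'$ on $X$ with
$$T'(aud^{-1},avd^{-1})=|\det a/\det d|^{\,n-2m}\,T'(u,v).$$
This is \eqref{mu} with $k=m$ and $\kappa(\mu)=2m-n\le m$.

The graphs of the matrices $B\in M_m$ form an open cell of $\Gr(m)$, and the
orthogonal complement of the graph of $B$ is the graph of $B^t$. The map
$\Phi\mapsto\Phi(1_m;B)$ identifies the sections supported in this cell with
$C_c^\infty(M_m)$. There $\diag(a,a)$ acts by conjugation and, by Lemma \ref{perp},
$\tau$ acts by transposition. By Theorem \ref{conj}, $\ell$ kills these sections.
So $T'$ vanishes where $\det u\ne0$.

The maps $(y,y')\mapsto(y+\lambda y',y')$ lie in $\mathrm{Sp}(E)$ and commute with
$\diag(a,a)$. Applying the same argument to the translates of $\ell$ by these maps,
we see that $T'$ vanishes on all regular pencils. Since $\kappa(\mu)\le m$, Theorem
\ref{singular} gives $T'=0$. Hence $\ell=0$.
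\end{proof}

\section{Rectangular Matrices over an Archimedean Field}

Let $\F=\R$ or $\C$. Write a point of $M_{n,m}\oplus M_{m,n}$ as
$$Z=\mtx{0&y\\x&0}.$$
The block diagonal group $L:=\GL_m(\F)\times\GL_n(\F)$ acts by conjugation and
preserves Lebesgue measure. The involution is $\tau Z=Z^t$. Let $Z^*$ be the
conjugate transpose, and $L_c$ the group of unitary elements of $L$. Let $\mc P$ be
the ring of complex valued polynomials in the real coordinates of $Z$. Let $\mc I$
be the ideal generated by the entries of the block diagonal matrix $[Z,Z^*]$.

\begin{lem}\label{trace}
If $P\in\mc P$ is $L_c$-invariant, then $P-P\circ\tau\in\mc I$.
\end{lem}

\begin{proof}
By the first fundamental theorem for the orthogonal and general linear groups, the
ring of invariants is generated by the functions $\tr(\epsilon\,w(Z,Z^*))$. Here
$\epsilon$ is the projection onto one of the two blocks and $w$ is a word of even
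length. Substituting $Z^t$ for $Z$ and transposing inside the trace reverses the
word $w$. Modulo $\mc I$, the order of its letters is immaterial.
\end{proof}

\begin{proof}[Proof of Theorem \ref{linear}(2) for archimedean $\F$]
Let $T$ be odd and $L$-invariant, and put $\gamma(Z):=\exp(-\tr ZZ^*)$. The space
$\mc P\gamma$ is dense in the Schwartz space. So it suffices to show that
$\langle T,P\gamma\rangle=0$ for homogeneous $P$. We use induction on $\deg P$.

After averaging we may assume that $P$ is $L_c$-invariant. Since $T$ is odd, we may
replace $P$ by $\frac12(P-P\circ\tau)$. By Lemma \ref{trace}, $P$ is now a sum of
terms $\tr(\xi[Z,Z^*])\,P_1$, with $\xi=\xi^*$ block diagonal and
$\deg P_1=\deg P-2$. Let $D_\xi$ be the vector field $Z\mapsto[\xi,Z]$. Then
$$D_\xi(P_1\gamma)=(D_\xi P_1)\gamma-2\tr(\xi[Z,Z^*])\,P_1\gamma.$$
The distribution $T$ kills the left side by invariance, and the first term on the
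right by induction. So it kills the last term.
\end{proof}

\section{General Linear Groups}

\begin{proof}[Proof of Theorem \ref{main}]
Write $\chi(\diag(h_1,h_2))=\chi_1(\det h_1)\chi_2(\det h_2)$, and put
$\mu:=\chi_1/\chi_2$. Let $T$ be odd and satisfy \eqref{bi}. By Lemma \ref{normal}
and \eqref{slice}, it suffices to show that $T|_{Y_k}=0$ for every $k$.

For $h=\diag(a,c,b,d)$ and $h'=\diag(a^{-1},d^{-1},b^{-1},c^{-1})$, we have
\begin{gather*}
h\,s(x,y,u,v)\,h'=s(bxa^{-1},\ ayb^{-1},\ cud^{-1},\ dvc^{-1}),\\
\chi(h)\chi(h')=\mu(\det c/\det d),\\
s(x,y,u,v)^t=s(y^t,x^t,u^t,v^t).
\end{gather*}
Let $\Delta(x,y,u,v)$ be the resultant of the characteristic polynomials of
$\zeta(s)|_{V_1}$ and $\zeta(s)|_{V_2}$, multiplied by a power of $\det s$ so large
that $\Delta$ is a polynomial divisible by $\det s$. Then $Y_k=\{\Delta\ne0\}$.
Since
$$\zeta(hsh')=h'^{-1}\zeta(s)h',\qquad\zeta(s^t)=(s\,\zeta(s)\,s^{-1})^t,
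\qquad\det(hh')=1,$$
the polynomial $\Delta$ is invariant under $s\mapsto hsh'$ and $s\mapsto s^t$.

Let $\varphi\in C_c^\infty(\F^\times)$. The distribution $\varphi(\Delta)\,T|_{Y_k}$
extends by zero to an odd distribution $T_\varphi$ on
$$(M_{n,m}\oplus M_{m,n})\times(M_k\oplus M_k).$$
In the archimedean case it is tempered, because multiplication by
$\varphi(\Delta)$ maps Schwartz functions on the vector space continuously to
Schwartz functions on $Y_k$.

Pairing $T_\varphi$ with a test function in $(u,v)$ gives a distribution satisfying
\eqref{inv}. By Theorem \ref{linear}(2), $T_\varphi$ is invariant under
$(x,y)\mapsto(y^t,x^t)$. In the same way, Corollary \ref{twisted} shows that it is
invariant under $(u,v)\mapsto(u^t,v^t)$. Being odd, it is zero. As $\varphi$ is
arbitrary, $T|_{Y_k}=0$. This proves (1).

By Theorem \ref{conj}, $\Hom_H(\pi^\vee,\chi^{-1})\simeq\Hom_H(\pi,\chi)$. So (2)
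follows from (1) and Theorem \ref{GK}.
\end{proof}

\section{Complex Symmetric Pairs}

In this section $\F=\C$. For an involution $\theta$ of a Lie algebra $\mf g$, write
$\mf g=\mf h\oplus\mf p$ for the decomposition into its $+1$ and $-1$ eigenspaces.

\subsection{Descent and regularity}
We use the following two results.

\begin{thm}\label{descent}\cite[Theorem 3.1.1]{AG}
Let a reductive group $\Gamma$ act on a smooth affine variety $X$, and let $\eta$ be
a character of $\Gamma$. Suppose that, for every $x$ with closed orbit, the normal
space to the orbit at $x$ carries no nonzero $(\Gamma_x,\eta)$-equivariant
distribution. Then $X$ carries no nonzero $(\Gamma,\eta)$-equivariant distribution.
\end{thm}

\begin{thm}\label{regular}\cite{LXY}
Every complex symmetric pair $(G,G^\theta)$, with $G$ reductive and possibly
disconnected, is regular in the sense of \cite[Definition 7.4.2]{AG}.
\end{thm}

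For semisimple $\mf g$, regularity means the following. Let $g\in G$ be such that
$\Ad(g)$ commutes with $\theta$, preserves every closed $G^\theta$-orbit in
$\mf p$, and has its square on $\mf p$ in the image of $G^\theta$. If $\Ad(g)$ fixes
all $G^\theta$-invariant distributions on the complement of the nilpotent cone in
$\mf p$, then it fixes all those on $\mf p$.

\begin{cor}\label{untwisted}
Let $\theta$ and $\sigma$ be commuting involutive automorphisms of a semisimple Lie
algebra $\mf g$. Suppose that $\sigma$ is the identity on a Cartan subspace $\mf a$
of $\mf p$. Let $K$ be the connected group of automorphisms of $\mf g$ with Lie
algebra $\mf h$. Then every $K$-invariant distribution on $\mf p$ is
$\sigma$-invariant.
\end{cor}

\begin{proof}
We use induction on $\dim\mf g$. Every closed orbit in $\mf p$ meets $\mf a$, so
$\sigma$ preserves it. The normal space at a nonzero $Z\in\mf a$ is the centralizer
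of $Z$ in $\mf p$. The induction hypothesis applies to the derived algebra of the
centralizer of $Z$ in $\mf g$, and the remaining summand of the normal space lies in
$\mf a$. Apply Theorem \ref{descent} to $K\rtimes\langle\sigma\rangle$ and its sign
character, on each set $\{f\ne0\}$ with $f$ a homogeneous invariant polynomial of
positive degree. This proves the assertion outside the nilpotent cone.

Let $G_1$ be the simply connected group of $\mf g$. Extend $\theta$ to
$(G_1\rtimes\langle\sigma\rangle)\times\{\pm1\}$ by $\theta(\sigma)=-\sigma$ and
$\theta(-1)=-1$. The fixed group is $G_1^\theta\times\{\pm1\}$. It acts on $\mf p$
through $K$, since $G_1^\theta$ is connected. Now apply Theorem \ref{regular} to
the element $\sigma$.
\end{proof}

\subsection{Hermitian pairs}
Let $G$ be simple and simply connected, and suppose that $H=G^\theta$ is not
semisimple. Then $H$ is a Levi subgroup with a one-dimensional center. Every
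character of $H$ factors through the algebraic character
$\Lambda:H\to H/[H,H]\simeq\C^\times$.

Choose a maximal torus in $H$, and a Chevalley involution $C$ of $G$ that inverts
it, with $C(E_\alpha)=-E_{-\alpha}$ on root vectors. Then $C$ commutes with
$\theta$. The anti-automorphism $\iota(g):=C(g)^{-1}$ preserves $H$ and $\Lambda$.
The vectors $E_\alpha+E_{-\alpha}$, for $\alpha$ among Harish-Chandra's strongly
orthogonal noncompact roots, span a Cartan subspace $\mf a$ of $\mf p$. Both $C$
and $\theta$ act on $\mf a$ by $-1$.

\begin{thm}\label{hermitian}
For every character $\chi$ of $H$, every distribution on $G$ satisfying \eqref{bi}
is $\iota$-invariant.
\end{thm}

\begin{proof}
We apply Theorem \ref{descent} to $(H\times H)\rtimes\langle\iota\rangle$. Every
closed double coset contains an element $a\in\exp\mf a$ \cite{Ri}, and
$\iota(a)=a$. Let a prime denote the centralizer of $a^2$. Under $Z\mapsto aZ$, the
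normal space at $a$ is $\mf p\cap\Ad(a^{-1})\mf p=\mf p'$.

The stabilizer of $a$ in $H\times H$ is $H'$, acting by
$g\mapsto(aha^{-1})gh^{-1}$. It acts on $\mf p'$ by the adjoint action, and the
character to be considered is
$$\chi_a(h):=\chi(aha^{-1})\chi(h)^{-1}.$$
This factors through $\Lambda_a(h):=\Lambda(aha^{-1})\Lambda(h)^{-1}$. The map
$\iota$ acts on $\mf p'$ by
$$\sigma:=\Ad(a^{-1})\circ\theta\circ C.$$
Since $\theta(a)=C(a)=a^{-1}$ and $\Ad(a^2)=1$ on $\mf g'$, the map $\sigma$ is an
involutive automorphism of $\mf g'$ commuting with $\theta$. It is the identity on
$\mf a$. From $\Lambda\circ C=\Lambda^{-1}$ we get
$\Lambda_a\circ\sigma=\Lambda_a$.

We must show that $\sigma$ fixes every $(H',\chi_a)$-equivariant distribution on
$\mf p'$. The part of $\mf p'$ central in $\mf g'$ lies in $\mf a$. The other
summands $\mf p_j$ belong to the minimal $\theta$-stable semisimple ideals
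$\mf g_j=\mf h_j\oplus\mf p_j$. If $\mf p_j\ne0$, then $\sigma$ preserves
$\mf g_j$, because it fixes the Cartan subspace $\mf a_j=\mf a\cap\mf g_j\neq0$. Let
$K_j\subseteq H'$ be the connected subgroup with Lie algebra $\mf h_j$. As in
Section 6, it suffices to treat a $(K_j,\chi_a)$-equivariant distribution $T$ on a
single $\mf p_j$.

If $\Lambda_a$ is trivial on $K_j$, use Corollary \ref{untwisted}. Otherwise
$\mf g_j$ is simple, and $\mf h_j$ is a Levi subalgebra with a one-dimensional
center. Since $\sigma$ preserves $\Lambda_a$, it fixes this center pointwise. So
$\sigma=\Ad(h)\sigma_0$ with $h\in K_j$, where $\sigma_0$ represents a diagram
automorphism fixing the noncompact simple root. There are three possibilities.
\begin{enumerate}
\item $\sigma_0=1$.
\item $\mf g_j=\mf{sl}_{2k}$, $\mf p_j=M_k\oplus M_k$, and
$\sigma_0(u,v)=(u^t,v^t)$. Then $\sigma_0$ fixes $T$ by Corollary \ref{twisted}.
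\item $\mf g_j=\mf{so}_{N+2}$ with $N\ge6$ even, $\mf p_j=\C^N\oplus\C^N$, and
$\sigma_0$ is a coordinate reflection of $\C^N$. A point of $\mf p_j$ consists of
four vectors of $\R^N$, so $\SO_N(\R)$ and $\mathrm O_N(\R)$ have the same orbits.
Averaging test functions over $\SO_N(\R)$ shows that $\sigma_0$ fixes $T$.
\end{enumerate}
In each case $\sigma_0$ is the identity on some Cartan subspace. All Cartan
subspaces of $\mf p_j$ are $K_j$-conjugate, so we may choose $\sigma_0$ to be the
identity on $\mf a_j$. Then $h$ centralizes $\mf a_j$, hence $\mf a$ and $a$. Thus
$\chi_a(h)=1$, and $\sigma$ fixes $T$.
\end{proof}

\subsection{Multiplicity one}

\begin{proof}[Proof of Theorem \ref{complex}]
The center of $G$ acts on $\pi$ by scalars. So we may replace $G$ by the simply
connected cover of its derived group, for which $G^\theta$ is connected. The pair
is then a product of pairs in which $G$ is simple, or is a product of two simple
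groups exchanged by $\theta$. The representation $\pi$ is a completed tensor
product, and it suffices to treat one factor.

If $H$ is semisimple, then $\chi$ is trivial. The assertion then follows from the
Gelfand--Kazhdan property proved in \cite{LXY}, together with \cite{Ru}; see also
\cite{Ge}. Otherwise Theorem \ref{hermitian} applies. For semisimple $g$, the
element $C(g)$ is conjugate to $g^{-1}$. Comparing characters gives
$\pi^\vee\simeq\pi\circ C$, so
$\Hom_H(\pi^\vee,\chi^{-1})\simeq\Hom_H(\pi,\chi)$. Theorem \ref{GK} completes the
proof.
\end{proof}

\end{document}
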